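\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\co}{\thinspace\colon}
\newcommand{\x}{\times}
\newcommand{\sm}{\setminus}

\title{Stein fillable 3--manifolds and the Thurston norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed, oriented 3--manifold $Y$ bounds a Stein domain exactly when it carries a positive open book. Many Heegaard Floer $L$--spaces do not. In the other direction, taut foliations provide weak symplectic fillings of the irreducible 3--manifolds with $b_1>0$, but weak fillability does not imply Stein fillability. We prove that, for irreducible $Y$,
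\[
Y\ \text{has non--zero Thurston norm}\quad\Longrightarrow\quad Y\ \text{bounds a Stein domain}.
\]
In fact $Y$ is the result of Legendrian surgery on a link in the standard 3--sphere, and the Euler classes of the contact structures so obtained determine the Thurston norm. Consequently, every closed hyperbolic 3--manifold has a finite cover which bounds a Stein domain, and all sufficiently small non--negative surgeries on a knot of genus at least two bound Stein domains.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A {\em Stein domain} is a compact complex surface $W$ with boundary, carrying a strictly plurisubharmonic function which has $\del W$ as its maximal level set and has no critical points there. The complex lines tangent to $\del W$ form a tight, positive contact structure, and contact structures which arise in this way are called {\em Stein fillable}. The simplest one is the standard structure $\xi_{\rm st}$ on the boundary of the unit ball. By a theorem of Eliashberg~\cite{El90} (see also~\cite{Go98}), if 2--handles are attached to $W$ along a Legendrian link, each with framing one less than the contact framing, then the result is again a Stein domain. The effect on the boundary is called {\em Legendrian surgery}.

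An open book is {\em positive} if its monodromy is a product of right--handed Dehn twists. By~\cite{LP01, AO01, Gi02}, a closed, oriented 3--manifold bounds a Stein domain if and only if it carries a positive open book. Both descriptions make it easy to produce examples, but neither helps much when the manifold is given in advance. This leaves the basic question:
\begin{equation}\label{e:bq}
\text{Which closed, oriented 3--manifolds bound Stein domains?}
\end{equation}

For Seifert fibered spaces the answer is known, by work of Gompf~\cite{Go98} and of Lecuona and Lisca~\cite{LL11}. The first manifold shown to have no filling was the Poincar\'e sphere with reversed orientation~\cite{Li98}, and there are also hyperbolic examples~\cite{KT17}. These manifolds are Heegaard Floer $L$--spaces, whose fillings are constrained by Donaldson's diagonalization theorem. Using this constraint, Lisca~\cite{Li14} showed that an open book on an $L$--space whose page is a one--holed torus supports a Stein fillable structure only if it is positive.

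Far from the $L$--spaces lie the irreducible manifolds with $b_1>0$. By Gabai~\cite{Ga83} they carry taut foliations, which by Eliashberg and Thurston~\cite{ET98} can be approximated by contact structures, and these are {\em weakly} symplectically fillable~\cite{El04, Et04}. The fillings come from capping off one end of $Y\x[0,1]$ and are never Stein. Nor can one upgrade fillings in general: there are strongly fillable contact structures without Stein fillings~\cite{Gh05}, even on hyperbolic manifolds~\cite{Mi22}.

In this paper we answer~\eqref{e:bq} for all irreducible manifolds whose Thurston norm does not vanish identically. Recall that the Thurston norm $x(a)$ of $a\in H_2(Y;\Z)$ is the minimum of $-\chi(F)$ over the embedded surfaces $F$ representing $a$, spherical components being ignored. By Eliashberg~\cite{El92}, the Euler class of any tight contact structure $\xi$ satisfies
\begin{equation}\label{e:ineq}
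|\langle e(\xi),a\rangle|\leq x(a).
\end{equation}

\begin{thm}\label{t:main}
Let $Y$ be a closed, connected, oriented, irreducible 3--manifold, and suppose that $a\in H_2(Y;\Z)$ satisfies $x(a)>0$. Then $Y$ is orientation--preserving diffeomorphic to the result of Legendrian surgery on a link in $(S^3,\xi_{\rm st})$. In particular, $Y$ bounds a simply connected Stein domain and carries a positive open book. The link can be chosen so that the resulting contact structure $\xi$ satisfies
\[
\langle e(\xi),a\rangle=-x(a).
\]
\end{thm}

Thus, on such a manifold the Thurston norm of any class is the largest value taken on it by the Euler class of a Stein fillable contact structure. The hypotheses do not involve the orientation, so the theorem applies to both $Y$ and $-Y$. They cannot be weakened to $b_1(Y)>0$, because the 3--torus bounds no simply connected Stein domain (see Remark~\ref{r:torus}).

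\begin{cor}\label{c:hyp}
A closed, oriented, hyperbolic 3--manifold with $b_1>0$ bounds a Stein domain. Every closed hyperbolic 3--manifold has a finite cover which bounds a Stein domain with each of its orientations.
\end{cor}

Since all sufficiently negative surgeries on a knot in $S^3$ bound Stein domains, it is for positive surgeries that~\eqref{e:bq} is most delicate. Here we obtain the following.

\begin{cor}\label{c:knots}
For every knot $K\subset S^3$ of genus at least two there is $\varepsilon>0$ such that $S^3_r(K)$ bounds a Stein domain for every rational $r\in[0,\varepsilon)$.
\end{cor}

The starting point of the proof is that on a {\em closed} surface positivity is no restriction, since every mapping class is a product of right--handed Dehn twists. If each non--separating curve on a surface $F\subset Y$ can be made Legendrian with the surface framing, and if this remains true after surgery, then $Y$ can be cut along $F$ and reglued at will by Legendrian surgeries. The flexibility of convex surfaces which makes this possible was discovered by Honda, Kazez and Mati\'c~\cite{HKM03}, in their classification of extremal tight contact structures on hyperbolic surface bundles. We combine it with a reduction of an arbitrary pair $(Y,F)$ to a fibration, in which one alternately reglues along $F$ and replaces $F$ with a surface spiralling around it. This reduction is modelled on the proof by Kronheimer and Mrowka of their non--vanishing theorem for sutured manifolds~\cite[\S6]{KM10}, which builds on ideas of Ghiggini~\cite{Gh08}, Ni~\cite{Ni07} and Juh\'asz~\cite{Ju08}. Legendrian surgeries were used to compare different closures of a sutured manifold by Baldwin and Sivek~\cite{BS16}. The main new step is Proposition~\ref{p:spiral}, which shows that flexibility passes from the spiralling surface back to $F$. It allows the induction to be run with Stein fillings in place of Floer groups. No foliations and no gauge theory are used.

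In Section~\ref{s:background} we collect the facts we need about convex surfaces and sutured manifolds, and we deduce Theorem~\ref{t:main} from a more precise statement, Theorem~\ref{t:newmain}. In Section~\ref{s:regluing} we study regluing and prove the theorem for surface bundles. Section~\ref{s:spiral} contains the spiralling construction, and Section~\ref{s:final} the induction.

\section{Background material and a refinement of Theorem~\ref{t:main}}\label{s:background}

All the contact structures below are positive, cooriented and tight. Let $C$ be a closed, connected, oriented surface of genus at least two in a contact 3--manifold. After a small perturbation $C$ is convex~\cite{Gi91}. Its dividing set $\Ga_C$ is then non--empty, has no contractible component, and splits $C$ into regions $R_+$ and $R_-$ with
\[
\langle e(\xi),[C]\rangle=\chi(R_+)-\chi(R_-)=\chi(C)-2\chi(R_-).
\]
We call $C$ {\em extremal} if $\langle e(\xi),[C]\rangle=\chi(C)$. For convex $C$ this means that $R_-$ is a union of annuli. A Legendrian curve on a surface is {\em untwisted} if its contact framing agrees with the surface framing. We shall use the following standard facts, for which we refer to~\cite[\S3 and \S5.3]{Ho00} and~\cite[\S2]{Ho02}.

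\begin{enumerate}
\item[(C1)] {\em Legendrian realization.} Let $c\subset C$ be a simple closed curve transverse to $\Ga_C$ and {\em non--isolating}, i.e.~such that each component of $C\sm(\Ga_C\cup c)$ is adjacent to $\Ga_C$. Then $c$ can be made Legendrian by an isotopy of $C$ through convex surfaces in a small neighborhood of $C$, and its twisting relative to $C$ is $-\frac12|c\cap\Ga_C|$.
\item[(C2)] {\em Folding.} If $c\subset R_+$ is non--isolating, a further small isotopy, supported near $c$, produces a convex surface whose negative region is the union of $R_-$ and an annular neighborhood of $c$.
\item[(C3)] {\em Imbalance.} Suppose that $C$ and $C'$ cobound a product, and that a Legendrian curve $c\subset C$ which crosses $\Ga_C$ is parallel in this product to an untwisted Legendrian curve in $C'$. Then the product contains a bypass for $C$, disjoint from $C'$ and attached along a subarc of $c$. (When $|c\cap\Ga_C|=2$ the bypass is degenerate, and as usual we perturb it to separate its endpoints.)
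\item[(C4)] {\em Bypass attachment.} The attaching arc of a bypass is the union of an arc $\si\subset R_-$ and an arc $\rho\subset R_+$, which we orient away from $\si$. Pushing $C$ across the bypass changes $R_-$ as follows. It is cut along $\si$, one of the two new ends is joined to $R_-$ at the final point of $\rho$ by a band running along $\rho$, and the other end is left free. The side of the attaching arc containing the free end will be called the {\em free side}. Whether it is the left or the right depends only on the side of $C$ from which the bypass is attached. If $\si$ cuts from $R_-$ a half--disk which lies on the other side and misses the final point of $\rho$, then the attaching arc is {\em trivial}. Along a trivial arc there is a bypass in every neighborhood of $C$. Attachments along disjoint arcs commute.
\end{enumerate}

Given a non--separating curve $\ga\subset C$, a {\em $\ga$--level} is a convex surface isotopic to $C$ whose negative region is a single annulus with core $\ga$. When we speak of levels in a product $C\x[0,1]$, the isotopy is understood to take place in the product. A {\em slice} is an embedded product $C\x[0,1]$ whose boundary components are a $\ga_0$--level and a $\ga_1$--level, with $\ga_0$ and $\ga_1$ not isotopic.

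We use the language of sutured manifolds as in~\cite{Ga83}, omitting the sutures from the notation. A sutured manifold $M$ is {\em balanced} if it has no closed components and no toral sutures, each component of $\del M$ contains a suture, and $\chi(R_+(M))=\chi(R_-(M))$. In this case $R_\pm(M)$ have no closed components. We need two results of Gabai, the second in a form due to Juh\'asz.

\begin{enumerate}
\item[(S1)] Let $N$ be a connected, taut sutured manifold without sutures, and let $0\neq z\in H_2(N,\del N;\Z)$. Then $z$ is represented by a surface $S$ which meets each component of $\del N$ in parallel, coherently oriented, non--separating curves, and such that the decomposition of $N$ along $S$ is taut~\cite[Lemma~0.7]{Ga87a}. It remains taut if the closed components of $S$ are discarded~\cite[Lemma~3.5]{Ga83}.
\item[(S2)] A taut, balanced sutured manifold can be turned into a product sutured manifold by finitely many decompositions, passing through balanced sutured manifolds. The decomposing surfaces can be chosen {\em good}: they have no closed components, and each of their boundary components meets both $R_+$ and $R_-$. See~\cite[Theorem~4.2]{Ga83} and~\cite[Theorem~8.2 and Lemma~4.5]{Ju08}.
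\end{enumerate}

By a {\em pair} $(Y,F)$ we mean a closed, connected, oriented 3--manifold $Y$ together with a non--empty, closed, oriented surface $F\subset Y$ all of whose components have genus at least two. We write $Y|F$ for $Y$ cut open along $F$. Its boundary consists of a copy $F^+$ of $F$ along which the coorientation of $F$ points outward, and a copy $F^-$ along which it points inward. We view it as a sutured manifold without sutures, with $R_\pm=F^\pm$. A {\em regluing} of $(Y,F)$ is a pair obtained by gluing $F^+$ back to $F^-$ via an orientation--preserving diffeomorphism of $F$ which preserves each component.

We say that a pair $(Y,F)$ is {\em fillable} if $Y$ carries a contact structure, obtained by Legendrian surgery on a link in $(S^3,\xi_{\rm st})$, for which the components of $F$ have pairwise disjoint tubular neighborhoods which are slices. The components of $F$ are then extremal.

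\begin{thm}\label{t:newmain}
Let $(Y,F)$ be a pair such that $Y$ is irreducible and $-\chi(F)=x([F])$. Then $(Y,F)$ is fillable.
\end{thm}

This implies Theorem~\ref{t:main}. Indeed, take a norm--minimizing representative of $a$ and discard its spheres and tori. What is left is a non--empty surface $F$ with $-\chi(F)=x([F])=x(a)$. By~\eqref{e:ineq} the Euler class of a tight contact structure vanishes on the discarded components, so the structure given by Theorem~\ref{t:newmain} satisfies $\langle e(\xi),a\rangle=\chi(F)=-x(a)$.

\section{Regluing by Legendrian surgery}\label{s:regluing}

We begin by showing that a slice contains a $\ga$--level for every $\ga$. This is the flexibility property of Honda, Kazez and Mati\'c~\cite{HKM03}. We include a proof, because we also need to find slices under weaker assumptions.

Let $C$ be an extremal convex surface contained in an open set $U$, and fix a side of $C$. Let $A$ be an annulus of $R_-$ with boundary components $d$ and $d^*$, and let $Q$ be the component of $R_+$ adjacent to $d$. We say that a properly embedded arc $\rho\subset Q$ starting on $d$ {\em carries a bypass} if there is a bypass in $U$, on the chosen side, attached along the union of $\rho$ and a spanning arc of $A$. By (C4), if $\rho$ ends on an annulus other than $A$, then the effect of the bypass is to delete $A$ from $R_-$. The following is a version of bypass rotation (cf.~\cite{HKM05}).

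\begin{lem}\label{l:rotation}
Suppose that $\rho$ carries a bypass. Let $\rho'\subset Q$ be an arc disjoint from $\rho$ which starts on $d$, immediately next to $\rho$ on the free side. Then $\rho'$ carries a bypass. In particular, if $\rho$ does not end on $d$, then every arc disjoint from $\rho$ which joins $d$ to another component of $\del Q$ carries a bypass.
\end{lem}

\begin{proof}
Let $\si\cup\rho$ be the attaching arc. Let $\si'$ be a nearby parallel copy of $\si$ on the free side, ending at the initial point of $\rho'$. Once the bypass has been attached, the thin rectangle between $\si$ and $\si'$ is a half--disk of the negative region, and $\si'\cup\rho'$ is trivial. So there is a bypass along it, and we may attach this bypass first. For the last sentence, slide the initial point of the given arc along $d$ until it is next to $\rho$ on the free side.
\end{proof}

Let $\be\subset Q$ be a curve which does not separate $Q$ and is disjoint from $\rho$. Then $\be$ and the attaching arc can be made Legendrian simultaneously, and the fold along $\be$ takes place in an invariant neighborhood of $C$, away from the attaching arc. A bypass can be prolonged across this neighborhood by a vertical strip. Therefore $\rho$ carries a bypass for $C$ if and only if it does so for the folded surface.

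Define the {\em complexity} of an extremal convex surface to be the pair consisting of the number of annuli of $R_-$ and the number of separating ones, ordered lexicographically.

\begin{lem}\label{l:move}
Let $C$ be an extremal convex surface which cobounds a product $P$ with a surface $C'$. Suppose that $C'$ contains an untwisted Legendrian curve whose projection to $C$ cannot be isotoped off $\Ga_C$. Let $U$ be an open set containing $P\sm C'$.
\begin{enumerate}
\item If $C$ is not a $\ga$--level for any $\ga$, then it is isotopic in $U$ to a convex surface of smaller complexity.
\item If $C$ is a $\ga$--level and $\be$ is a non--separating curve in $C\sm\ga$, then $C$ is isotopic in $U$ to a $\be$--level. Moreover, $U$ contains a slice whose levels are isotopic to $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Put the projected curve in minimal position with respect to $\Ga_C$ and apply (C1) and (C3). We find $A$, $d$, $d^*$ and $Q$ as above, and an arc $\rho\subset Q$ which carries a bypass and is not boundary parallel.

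Call an annulus $A'\neq A$ of $R_-$ a {\em target} if some arc from $d$ to $A'$ carries a bypass. Call a curve $\be\subset Q$ which does not separate $Q$ a {\em target} if, after folding along $\be$, some arc from $d$ to the new annulus carries a bypass. In the first case we can delete $A$. In the second we can replace $A$ with a neighborhood of $\be$.

We claim that a target exists. This is clear if $\rho$ ends on an annulus other than $A$. Otherwise, let $Q'$ be the component of $Q\sm\rho$ on the free side of $\rho$. By Lemma~\ref{l:rotation}, each annulus $A'\neq A$ adjacent to $Q'$ is a target, and so is each curve in $Q'$ which does not separate $Q$. There are three cases.
\begin{itemize}
\item The arc $\rho$ ends on $d^*$. Then $Q'=Q\sm\rho$ has the same genus as $Q$ and is adjacent to the same annuli. Since $C$ is not a torus, $Q'$ has positive genus or is adjacent to some $A'\neq A$.
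\item The arc $\rho$ ends on $d$ and does not separate $Q$. Closing it up along $d$ and pushing off, we obtain a curve in $Q'$ which does not separate $Q$.
\item The arc $\rho$ ends on $d$ and separates $Q$. Since $Q'$ is not a disk, it has positive genus, or is adjacent to some $A'\neq A$, or contains $d^*$. In the last event Lemma~\ref{l:rotation} takes us back to the first case.
\end{itemize}
The claim is proved.

(1) Suppose that $Q$ is adjacent to an annulus $A'\neq A$. If a curve $\be$ is a target, then Lemma~\ref{l:rotation}, applied to the folded surface, gives an arc from $d$ to $A'$ which misses $\be$ and carries a bypass. So in any case some annulus is a target, and we can delete $A$. If $Q$ is adjacent only to $A$ then $\del Q=d$, because $\del Q=d\cup d^*$ would make $C$ a $\ga$--level. In this case $A$ is separating, and we can replace it with a non--separating annulus.

(2) Here $Q=C\sm A$, so some curve $\be_0$ is a target. We show that every curve $\be_1\subset Q$ meeting $\be_0$ transversely once is a target too. Fold along $\be_0$, and let $d'$ be a boundary component of the new annulus which is joined to $d$ by an arc carrying a bypass. By the usual cut--and--paste argument, any two arcs from $d$ to $d'$ in the positive region are related by a sequence of such arcs in which consecutive ones are disjoint. By Lemma~\ref{l:rotation}, all of them carry bypasses. The complement in $Q$ of the one--holed torus filled by $\be_0\cup\be_1$ is connected, so it contains an arc $\rho^*$ from $d$ to $d^*$. This arc is disjoint from some arc from $d$ to $d'$, hence it carries a bypass. Now undo the fold along $\be_0$, fold along $\be_1$, and apply Lemma~\ref{l:rotation} to $\rho^*$. It follows that $\be_1$ is a target.

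Any two non--separating curves in $Q$ are related by a sequence of curves in which consecutive ones meet once. So $\be$ is a target, and we obtain a $\be$--level. It lies on one side of a parallel copy of $C$, and the two surfaces cobound a slice.
\end{proof}

Recall that two curves {\em fill} $C$ if no essential curve can be isotoped off each of them.

\begin{prop}\label{p:freedom}
Consider a tight contact structure on $C\x[0,1]$ for which $C$ is extremal.
\begin{enumerate}
\item If $C\x\{0\}$ and $C\x\{1\}$ contain untwisted Legendrian curves whose projections fill $C$, then $C\x(0,1)$ contains a slice.
\item If $C\x[0,1]$ is a slice and $c_1,\ldots,c_n\subset C$ are non--separating curves, then $C\x(0,1)$ contains pairwise disjoint $c_i$--levels, $i=1,\ldots,n$, and a slice disjoint from them.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), Lemma~\ref{l:move} applies with $U=C\x(0,1)$ to every convex surface in $U$ isotopic to $C\x\{1/2\}$. One of minimal complexity is a $\ga$--level, and the second part of the lemma gives a slice.

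In (2), let the boundary consist of a $\ga_0$--level and a $\ga_1$--level. Any non--separating curve $\ga$ differs from one of the $\ga_i$. It therefore cannot be isotoped off some non--separating curve of $C\sm\ga_i$, and by (C1) the latter can be made an untwisted Legendrian curve on a $\ga_i$--level near the boundary. So Lemma~\ref{l:move}(2) applies to every $\ga$--level in $U$. Any two non--separating curves in $C$ are related by a sequence in which consecutive curves are disjoint and have connected complement. Indeed, it suffices to check this for two curves meeting once, and both are related in this way to a non--separating curve in the complement of their union. Hence $U$ contains a $\ga$--level for every $\ga$.

Taking $\ga\neq\ga_0,\ga_1$, we split the slice into two slices. Repeating this, we find $n+1$ disjoint slices in $U$, and for $i\leq n$ we choose a $c_i$--level in the $i$--th of them.
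\end{proof}

\begin{prop}\label{p:reglue}
Every regluing of a fillable pair is fillable.
\end{prop}

\begin{proof}
Let $(Y,F)$ be fillable, and let $c$ be a non--separating curve on a component $C$ of $F$. By Proposition~\ref{p:freedom}(2), the slice around $C$ contains a $c$--level and a smaller slice disjoint from it. By (C1), the core of the negative annulus of the $c$--level can be made an untwisted Legendrian curve. Legendrian surgery on it has framing $-1$ relative to the surface, so it reglues $Y$ along $C$ by the right--handed Dehn twist along $c$. The smaller slice and the slices around the other components are unaffected. Since successive Legendrian surgeries can be performed at once on a link, the new pair is fillable.

The mapping class group of a closed surface is generated by the twists along non--separating curves, which are all conjugate. By the chain relation the identity is a non--empty product of right--handed ones, so the right--handed ones generate the group as a monoid. The statement follows.
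\end{proof}

\begin{prop}\label{p:bundles}
If $Y$ fibers over the circle with connected fiber of genus $g\geq2$, and $F$ is a non--empty union of coherently oriented fibers, then $(Y,F)$ is fillable.
\end{prop}

\begin{proof}
By Propositions~\ref{p:freedom}(2) and~\ref{p:reglue}, it is enough to treat one fiber in one bundle of each genus. The positive torus knot $T_{2,2g+1}$ has a Legendrian representative with $tb=2g-1$ and rotation number $0$. After $2g-2$ stabilizations of the same sign we have $tb=1$ and rotation number $\pm(2g-2)$. Legendrian surgery then gives $Y=S^3_0(T_{2,2g+1})$, which is a bundle with fiber of genus $g$. The Euler class evaluates on the fiber as the rotation number~\cite[Proposition~2.3]{Go98}, so for one choice of sign the fiber is extremal.

Let $C$ be a convex surface isotopic to the fiber and of minimal complexity, and let $C'$ be a nearby parallel copy of $C$. The two surfaces also cobound a product going the long way around $Y$, across which $\Ga_C$ and $\Ga_{C'}$ differ by the monodromy. The monodromy is periodic, with quotient a sphere with three cone points, so it preserves no essential multicurve. Hence some component $\be$ of $\Ga_C$ is not isotopic across the product to a component of $\Ga_{C'}$.

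There is a non--isolating curve in $C'\sm\Ga_{C'}$ which cannot be isotoped off $\be$. If $\be$ crosses $\Ga_{C'}$ essentially, take the core of a negative annulus. Otherwise $\be$ is a non--peripheral curve in a positive region $Q$ of $C'$, and we take a curve of $Q$ crossing it essentially, non--separating in $Q$ if $Q$ has positive genus. By (C1), Lemma~\ref{l:move} applies. Its first part shows that $C$ is a $\ga$--level, and its second part provides a slice.
\end{proof}

\section{A spiralling construction}\label{s:spiral}

The goal of this section is Proposition~\ref{p:spiral}, which relates the fillability of $(Y,F)$ to a sutured manifold decomposition of $Y|F$. A properly embedded, oriented surface $S\subset Y|F$ is {\em admissible, of multiplicity $m\geq1$}, if it has no closed components and meets each component of $F^+\cup F^-$ in $m$ parallel, coherently oriented copies of a non--empty multicurve with connected complement. Note that such a multicurve represents a primitive homology class.

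If $M$ is a sutured manifold and $T$ is a compact oriented surface, we write $M\cup(T\x I)$ for a manifold obtained by gluing $\del T\x I$ to the union of the annular sutures of $M$, in such a way that its boundary consists of the closed oriented surfaces $R_+(M)\cup(T\x\{1\})$ and $R_-(M)\cup(T\x\{0\})$.

\begin{prop}\label{p:spiral}
Let $(Y,F)$ be a pair, let $S\subset Y|F$ be admissible of multiplicity $m$, and let $M$ be the result of decomposing $Y|F$ along $S$. Then there are a regluing $(Y',F)$ and, for all sufficiently large $k$, pairs $(Y',F_k)$ with the following properties.
\begin{enumerate}
\item $Y'|F_k=M\cup(Z_k\x I)$, where each component of $Z_k$ has non--empty boundary, and genus tending to infinity with $k$. If $m=1$, then $Z_k$ has one component for each component $C$ of $F$, and this is attached to all the sutures arising from $S\cap(C^+\cup C^-)$.
\item If $(Y',F_k)$ is fillable, then $(Y,F)$ is fillable.
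\end{enumerate}
\end{prop}

\begin{proof}
Choose $u\co Y|F\to\R/\Z$ having $S=u^{-1}(0)$ as a cooriented regular level set. On each boundary component $u$ represents $m$ times a primitive class. The mapping class group acts transitively on primitive classes, so there is a regluing
\[
Y'=(Y|F)\cup(F\x[0,1]),\qquad F\x\{0\}=F^+,\quad F\x\{1\}=F^-,
\]
over which $u$ extends. Denote by $u_t$ the restriction of $u$ to $F\x\{t\}$. Define $f_k\co Y'\to\R/\Z$ by $f_k=u$ on $Y|F$ and $f_k(p,t)=u_t(p)+kt$ on $F\x[0,1]$. For large $k$ we have $\del f_k/\del t>0$, and we let $F_k$ be $f_k^{-1}(0)$, with its corners smoothed. If $b\in H_2(Y';\Z)$ is dual to $u$, then
\begin{equation}\label{e:class}
[F_k]=b+k[F].
\end{equation}

(1) Let $\pi\co\tilde F\to F$ be the $\Z$--cover induced by $u_0$, and lift the homotopy $u_t$ to $\tilde u_t\co\tilde F\to\R$. Set
\[
E_k=\{q\in\tilde F\ |\ \tilde u_0(q)\leq0,\ \tilde u_1(q)\geq-k\}.
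\]
For $q\in E_k$ there is a unique $t(q)\in[0,1]$ solving $\tilde u_t(q)+kt=0$, and $q\mapsto(\pi(q),t(q))$ identifies $E_k$ with $F_k\cap(F\x[0,1])$.

Over a component $C$ of $F$, the cover $\tilde F$ consists of $m$ copies of a connected infinite cyclic cover. In each copy, $E_k$ is the compact piece lying between a lift of the multicurve in $C^+$ and a lift of the multicurve in $C^-$. This piece is connected, because both multicurves have connected complement. Since $C$ has genus at least two, it contains a one--holed torus on which $u_0$ is null--homotopic. As $k$ grows each piece contains more and more lifts of this torus, so its genus tends to infinity. Every component of $F_k$ contains one of the pieces, hence $(Y',F_k)$ is a pair. Furthermore, $E_{k+1}$ is obtained from $E_k$ by adding a copy of $F^-$ cut along $\del S$. Therefore
\begin{equation}\label{e:chi}
\chi(F_k)=\chi_0+k\chi(F),
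\end{equation}
with $\chi_0$ independent of $k$.

The surface $F_k$ cuts the vertical lines of $F\x[0,1]$ into segments. Those with an end on $F^\pm$ form collars on $F^\pm\sm\del S$, and adding them to $Y|F$ cut along $S$ gives $M$. The others have both ends on $F_k$. The vertical line going up from $q\in E_k$ meets $F_k$ again exactly when $q\in E_{k-1}$. So these segments form a product $Z_k\x I$ with $Z_k=E_{k-1}$. Its vertical boundary has one annulus for each component of $\del S$, and is glued to the sutures of $M$. This proves (1).

(2) Let $\xi$ be a contact structure showing that $(Y',F_k)$ is fillable. By~\eqref{e:class}, \eqref{e:chi} and~\eqref{e:ineq},
\[
k\big(\langle e(\xi),[F]\rangle-\chi(F)\big)=\chi_0-\langle e(\xi),b\rangle\leq\chi_0+x(b).
\]
The right--hand side depends neither on $k$ nor on $\xi$. By~\eqref{e:ineq}, each component of $F$ contributes a non--negative integer to the term in parentheses. So, for large $k$, all the components of $F$ are extremal.

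It remains to find slices around them. For each component $C$ of $F$ make the following choices, independently of $k$. Take a one--holed torus $T_0\subset C$ on which $u_0$ is null--homotopic, and a non--separating curve $c_0\subset T_0$. Take a pseudo--Anosov diffeomorphism $\psi$ of $C$ acting trivially on homology, which exists by~\cite{Th88}. Replacing $\psi$ with a high power, we may assume that $c_0$ and $c_1=\psi(c_0)$ fill $C$. The map $u_0$ is also null--homotopic on $T_1=\psi(T_0)$.

For large $k$, the torus $T_0$ has a lift to $E_k$ lying in $C\x(0,1/2)$, and $T_1$ has one lying in $C\x(1/2,1)$. Let $\tilde c_0,\tilde c_1\subset F_k$ be the corresponding lifts of $c_0$ and $c_1$. They are non--separating in $F_k$, since they are so in the lifted tori. Let $L\subset F_k$ be the link formed by these curves as $C$ varies, framed by $F_k$. By Proposition~\ref{p:freedom}(2) and (C1), the components of $L$ can be realized as untwisted Legendrian curves on disjoint levels of the slices around $F_k$. As they are disjoint on $F_k$, sliding them from level to level does not change the framed link. So, after an isotopy of $\xi$, the link $L$ itself is Legendrian and its contact framing is the given one.

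The lift of $T_i$ is the graph of a function on $T_i$. Extending the two functions to $C$, with values in $(0,1/2)$ and $(1/2,1)$ respectively, we obtain disjoint parallel copies of $C$ in $C\x(0,1)$. They contain $\tilde c_0$ and $\tilde c_1$ as untwisted Legendrian curves. By Proposition~\ref{p:freedom}(1) there is a slice between them. Thus $(Y',F)$ is fillable, and by Proposition~\ref{p:reglue} so is $(Y,F)$.
\end{proof}

To start the induction we need an admissible surface in an arbitrary $Y|F$. Its homology class is provided by the next lemma.

\begin{lem}\label{l:class}
Let $N$ be a compact, oriented 3--manifold whose boundary components $C_1,\ldots,C_r$, $r\geq1$, have genus at least two. Then there are $m\geq1$ and a class in $H^1(N;\Z)$ whose restriction to each $C_i$ is $m$ times a primitive class.
\end{lem}

\begin{proof}
Let $H_i=H^1(C_i;\Z)$, and endow $H=\bigoplus H_i$ with its unimodular intersection form. The image of $H^1(N;\Z)$ in $H$ is isotropic and of half rank. Let $\La$ be the smallest direct summand of $H$ containing it. It suffices to find an element of $\La$ all of whose components are primitive, since a positive multiple of it lies in the image.

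First tensor with $\Q$ or with $\Z/p$, $p$ prime, so that $\La$ becomes a Lagrangian subspace. Let $L=\bigoplus L_i$ be maximal among the sums of isotropic subspaces $L_i\subset H_i$ with $L\cap\La=0$. If some $L_i$ were not Lagrangian, there would be $y,z\in H_i$ orthogonal to $L$ with $y\cdot z\neq0$. By maximality both would be congruent modulo $L$ to elements of $\La$, and these would have the same non--zero product, which is impossible. So $\La$ projects isomorphically onto $\bigoplus H_i/L_i$, and each summand has dimension at least two. Going back to $\Z$, we conclude that:
\begin{itemize}
\item for each prime $p$, some element of $\La$ has no component divisible by $p$;
\item each projection $\La\to H_i$ has rank at least two.
\end{itemize}

Choose $w\in\La$ with all its components $w_i$ non--zero. Let $\mathcal P$ be the finite set of primes which are at most $r$ or divide some $w_i$. By the Chinese remainder theorem there is a coset of a finite index subgroup of $\La$ whose elements have no component divisible by a prime in $\mathcal P$. Such a coset is not contained in finitely many proper subspaces of $\La\otimes\Q$, so it contains an element $v$ with $v_i\wedge w_i\neq0$ for all $i$.

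Now consider $v+nw$ for $n\in\Z$. A prime dividing $v_i+nw_i$ divides $v_i\wedge w_i$, so only finitely many primes $p$ need attention. If $p\in\mathcal P$, we require $n\equiv0\bmod p$. Otherwise each $i$ rules out at most one residue of $n$ modulo $p$, and $p>r$. Hence for some $n$ all the components of $v+nw$ are primitive.
\end{proof}

\section{The proof of Theorem~\ref{t:newmain} and of the corollaries}\label{s:final}

Let $M$ be a balanced sutured manifold. Adapting the terminology of~\cite{KM10}, we call a pair $(Y,F)$ a {\em closure} of $M$ if
\[
Y|F=M\cup(T\x I),\qquad F^+=R_+(M)\cup(T\x\{1\}),\quad F^-=R_-(M)\cup(T\x\{0\}),
\]
where each component of $T$ has positive genus and non--empty boundary. Since $R_\pm(M)$ have no closed components, every component of $F^\pm$ contains a component of $T$.

\begin{lem}\label{l:step}
Let $M$ and $M'$ be balanced sutured manifolds, with $M'$ obtained by decomposing $M$ along a good surface $S$. If every closure of $M'$ is fillable, then every closure of $M$ is fillable.
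\end{lem}

\begin{proof}
We may assume that $\del S$ crosses the annular sutures in vertical arcs. Let $(Y,F)$ be a closure of $M$. Suppose first that it has two additional properties:
\begin{enumerate}
\item[(a)] sutures lying on the same component of $\del M$ are glued to the same component of $T\x I$;
\item[(b)] each component of $T$ has large genus compared with the number of vertical arcs of $\del S$.
\end{enumerate}
The vertical arcs determine a finite set of signed points on $\del T$. The sutures on a component of $\del M$ bound a subsurface, so they have algebraic intersection zero with $\del S$. By (a), the signs add up to zero on each component of $T$. By (b), there is a properly embedded, oriented 1--manifold $\al\subset T$ bounded by these points, which meets every component of $T$ and has connected complement in it. (In a component containing none of the points we take a non--separating closed curve.) Set
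\[
\bar S=S\cup(\al\x I)\subset Y|F.
\]
Since $S$ is good, each component of $\del\bar S$ contains a copy of a component of $\al$. So it is crossed exactly once by a closed curve in $T\x\del I$ which misses the rest of $\del\bar S$. It follows that $\bar S$ is admissible of multiplicity one.

Let $T_\al$ be $T$ cut along $\al$. Decomposing $Y|F$ along $\bar S$ gives $M'$ with $T_\al\x I$ attached along portions of its sutures. By Proposition~\ref{p:spiral}(1) we have
\[
Y'|F_k=M'\cup(T'\x I),\qquad T'=T_\al\cup Z_k,
\]
where the two copies of $\al$ in $\del T_\al$ are glued to $\del Z_k$. Each component of $T'$ contains both a component of $Z_k$ and a component of $T_\al$, so it has positive genus and non--empty boundary. Thus $(Y',F_k)$ is a closure of $M'$. It is fillable by assumption, and so is $(Y,F)$ by Proposition~\ref{p:spiral}(2).

Now let $(Y,F)$ be an arbitrary closure of $M$. Let $\al\subset T$ consist of one non--separating closed curve in each component. Then $\al\x I$ is admissible of multiplicity one, and Proposition~\ref{p:spiral} gives pairs with
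\[
Y'|F_k=M\cup(T'\x I),\qquad T'=T_\al\cup Z_k.
\]
These are closures of $M$, and for large $k$ they satisfy (b). They also satisfy (a). Indeed, suppose that two sutures are adjacent to the same component of $R_\pm(M)$. Then the components of $T$ glued to them lie in the same component $C^\pm$ of $F^\pm$, and both are joined to the component of $Z_k$ associated with $C$. Any two sutures on a component of $\del M$ are related by a chain of such adjacencies. By the first part of the proof $(Y',F_k)$ is fillable, and therefore so is $(Y,F)$.
\end{proof}

\begin{prop}\label{p:closures}
Every closure of a taut, balanced sutured manifold is fillable.
\end{prop}

\begin{proof}
If $(Y,F)$ is a closure of a product sutured manifold, then $Y|F$ is a product. Since $Y$ is connected, it fibers over the circle and $F$ is a union of coherently oriented fibers. So Proposition~\ref{p:bundles} applies. The general case follows from (S2) and Lemma~\ref{l:step}, by induction on the number of decompositions.
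\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:newmain} and~\ref{t:main}]
The surface $F$ is norm--minimizing and has no spheres or tori, so it is incompressible. As $Y$ is irreducible, the sutured manifold $Y|F$ is taut. Apply Lemma~\ref{l:class} to $N=Y|F$, and then apply (S1) to the dual homology class on each component of $N$. After discarding closed components, we obtain a surface $S$ which meets each component of $\del N$ in $m$ parallel, coherently oriented, non--separating curves, and such that the result $M$ of decomposing $N$ along $S$ is taut. In particular, $S$ is admissible.

The sutured manifold $M$ is balanced. Indeed, $R_\pm(M)$ is the union of a copy of $S$ and of $F^\pm$ cut along $\del S$, so $\chi(R_+(M))=\chi(R_-(M))$. Each piece of $F^\pm$ has one boundary component on a suture, and each component of $S$ is adjacent to a suture or to such a piece. So $R_\pm(M)$ have no closed components.

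By Proposition~\ref{p:spiral}(1), for large $k$ the pair $(Y',F_k)$ is a closure of $M$. It is fillable by Proposition~\ref{p:closures}, and hence $(Y,F)$ is fillable by Proposition~\ref{p:spiral}(2). This proves Theorem~\ref{t:newmain}, and we saw in Section~\ref{s:background} that Theorem~\ref{t:main} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hyp}]
A closed hyperbolic 3--manifold is irreducible and atoroidal, so every non--zero class in its second homology has positive norm. This gives the first statement. The second follows because, by Agol's theorem~\cite{Ag13}, some orientable finite cover has $b_1>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:knots}]
By Gabai~\cite{Ga87b}, $S^3_0(K)$ is irreducible and a generator of its second homology has norm $2g(K)-2>0$. So it carries a Stein fillable contact structure. Let $\mu$ and $\lambda$ be the meridian and the longitude of $K$. The dual knot $K^*\subset S^3_0(K)$ has meridian $\lambda$, and we use $-\mu$ as its longitude. Take a Legendrian representative of $K^*$, with contact framing $\tau\in\Z$. For every rational $s<\tau$, the $s$--surgery on $K^*$ can be realized by a sequence of Legendrian surgeries~\cite{DG04}. Its slope is $s\lambda-\mu$, so for $s<\min(\tau,0)$ the result is $S^3_r(K)$ with $r=-1/s$. These values of $r$ include all sufficiently small positive rationals.
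\end{proof}

\begin{rem}\label{r:bundles}
We do not claim that our contact structures are those obtained by perturbing Gabai's foliations. For a bundle with pseudo--Anosov monodromy, however, there is only one tight contact structure for which the fiber is extremal, and it is the perturbation of the fibration~\cite{HKM03}. By Proposition~\ref{p:bundles} this structure is always Stein fillable.
\end{rem}

\begin{rem}\label{r:torus}
The assumption on the genus enters in an essential way in Lemma~\ref{l:move}, and Proposition~\ref{p:bundles} fails for $g=1$. Indeed, every Stein domain bounded by the 3--torus is diffeomorphic to $T^2\x D^2$~\cite{El96, We10}, so the 3--torus is not the result of Legendrian surgery on a link in $S^3$. Among irreducible manifolds with $b_1>0$, our results leave~\eqref{e:bq} unanswered exactly for those whose second homology is generated by embedded tori.
\end{rem}

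\end{document}
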